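# Quantum Entropy Estimation: The Optimal Number of Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many coherent queries a quantum algorithm needs to estimate the Shannon entropy of a distribution on $n$ symbols to within $\varepsilon$. The answer is
$$\Theta\Big(\sqrt{\frac n\varepsilon}+\frac{\log n}{\varepsilon}\Big),$$
with no hidden logarithmic factors. The best previous upper bound was $\tilde O(\sqrt n/\varepsilon)$. That bound had been claimed to be optimal, and our algorithm shows that it is not.

The same algorithm estimates the von Neumann entropy of an $n$-dimensional state with $O(n/\sqrt\varepsilon+(\log n)/\varepsilon)$ queries. This improves on $\tilde O(n/\varepsilon)$ and meets the known lower bound up to logarithmic factors. We also determine, up to constant factors, the query complexity of the Tsallis and Rényi entropies of a distribution for every order in $(0,1)$.

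## 1 Introduction

The classical sample complexity of entropy estimation is well understood. For a distribution on $n$ symbols and additive error $\varepsilon$, it is [1–3]
$$\Theta\Big(\frac{n}{\varepsilon\log n}+\frac{\log^2n}{\varepsilon^2}\Big).\tag{1}$$
When the distribution is produced by a circuit, a quantum algorithm can run the circuit coherently, forwards and backwards. The study of property estimation with such access began in [4], and entropy has since been one of its main test cases.

Successive algorithms used $\tilde O(\sqrt n/\varepsilon^2)$ queries [5], $\tilde O(\sqrt n/\varepsilon^{1.5})$ queries [6], and $\tilde O(\sqrt n/\varepsilon)$ queries [7]. The last bound was made explicit in [8] as
$$O\Big(\frac{\sqrt n}{\varepsilon}\log^{4.5}\frac n\varepsilon\Big).\tag{2}$$
In the other direction, [9] proved that $\tilde\Omega(\sqrt n)$ queries are needed for constant $\varepsilon$. Lifting (1) from samples to queries [10] gives
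$$\Omega\Big(\sqrt{\frac{n}{\varepsilon\log n}}+\frac{\log n}{\varepsilon}\Big).\tag{3}$$
The gap between (2) and (3) is polynomial. For $\varepsilon=1/n$, the two bounds are about $n^{3/2}$ and $n$.

In this paper we close the gap with a new algorithm and a sharper lower bound. The results have three notable features.

**A polynomial improvement.** The algorithm saves a factor of $\min\{\sqrt n,1/\sqrt\varepsilon\}$ over (2), up to logarithms. A lower bound of $\Omega(\sqrt n/\varepsilon)$ was claimed in [7]. Theorem 1 below shows that this claim cannot hold for small $\varepsilon$. The algorithm of [7] is unaffected.

**Exact order.** Our bounds for distributions match up to constants. They show that the $\log n$ saving in the first term of (1) has no counterpart for quantum queries.

**Unknown eigenbasis.** One construction handles both distributions and quantum states.

We now define the model. An *oracle* is a unitary $U$ on $\mathcal H=\mathbb C^n\otimes\mathbb C^{n'}$ that prepares an unknown unit vector $v=U|0\rangle$. A *query* is a controlled application of $U$ or $U^\dagger$. Viewing $v$ as an $n\times n'$ matrix, we consider two settings.

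- In the *distribution setting*, $\rho_v$ is the diagonal part of $vv^\dagger$. Thus $v=\sum_i\sqrt{p_i}\,|i\rangle|\psi_i\rangle$ for arbitrary unit vectors $\psi_i$, and $\rho_v=\operatorname{diag}(p)$.
- In the *state setting*, $\rho_v=vv^\dagger$.

An estimator has *error* $\varepsilon$ if, for every oracle, its output is within $\varepsilon$ of the true value with probability at least $2/3$. The *query complexity* is the least number of queries that suffices for every $n'$. We count only queries and make no claim about the number of other gates.

With natural logarithms, the properties that we study are as follows.

**Shannon entropy** is $H(p):=-\sum_ip_i\log p_i$.

**Von Neumann entropy** is $S(\rho):=-\operatorname{tr}\rho\log\rho$.

**Tsallis and Rényi entropy** of order $\alpha\in(0,1)$ are $(F_\alpha-1)/(1-\alpha)$ and $(\log F_\alpha)/(1-\alpha)$, respectively, where $F_\alpha(p):=\sum_ip_i^\alpha$.

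Throughout, $n\ge2$. The upper bounds below hold for all $\varepsilon\le1$, and the lower bounds hold for all $\varepsilon$ below a positive constant. In Theorems 3 and 4, constants may depend on $\alpha$.

**Theorem 1 (Shannon entropy).** *The query complexity of estimating $H(p)$ with error $\varepsilon$ is*
$$\Theta\Big(\sqrt{\frac n\varepsilon}+\frac{\log n}\varepsilon\Big).$$

In the upper bound, $n$ can be replaced by any known bound $r\ge 2$ on the support size, however large the alphabet. The lower bound holds even for the stronger oracle that gives access to the entries of a long string whose empirical distribution is $p$.

Similarly, for quantum states,

**Theorem 2 (Von Neumann entropy).** *If $\rho$ has dimension $n$ and rank at most $r$, then $S(\rho)$ can be estimated with error $\varepsilon$ using*
$$O\Big(\sqrt{\frac{nr}\varepsilon}+\frac{\log 2r}\varepsilon\Big)$$
*queries.*

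The earlier bounds were $\tilde O(n/\varepsilon^{1.5})$ [6] and, recently, $\tilde O(r/\varepsilon)$ [11]. Up to logarithms, Theorem 2 improves on the latter when $r\gg\varepsilon n$, and the latter remains better for smaller ranks. Wang [12] proved that $\tilde\Omega(n^2/\varepsilon+1/\varepsilon^2)$ copies of $\rho$ are necessary, which lifts [10] to $\tilde\Omega(n/\sqrt\varepsilon+1/\varepsilon)$ queries. Hence Theorem 2 with $r=n$ is optimal up to logarithmic factors.

For orders below one,

**Theorem 3 (Tsallis entropy).** *For $\alpha\in(0,1)$, the query complexity of estimating the Tsallis entropy of $p$ with error $\varepsilon$ is*
$$\Theta\Big(\Big(\frac n\varepsilon\Big)^{1/(2\alpha)}+\frac{n^{1-\alpha}}\varepsilon\Big).$$

**Theorem 4 (Rényi entropy).** *For $\alpha\in(0,1)$, the query complexity of estimating the Rényi entropy of $p$ with error $\varepsilon$ is*
$$\Theta\Big(\Big(\frac n\varepsilon\Big)^{1/(2\alpha)}+\frac{n^{(1-\alpha)/(2\alpha)}}\varepsilon\Big).$$

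The Tsallis problem was posed in [8], which gave the upper bound $\tilde O(n^{1/\alpha-1/2}/\varepsilon^{1/\alpha})$. That paper also proved the lower bound of Theorem 3 up to logarithms, in a restricted range of $\varepsilon$ when $\alpha<1/2$. For Rényi entropy, [13] gave $\tilde O(n^{1/(2\alpha)}/\varepsilon^{1+1/(2\alpha)})$. Improved bounds for these two problems appear in the recent papers [14, 15]. Theorems 3 and 4 give the exact order for all alphabet sizes and all small $\varepsilon$.

## 2 Outline and technique overview

Earlier entropy estimators evaluate a function of $p_i$ for one symbol $i$ at a time, in superposition, and then apply amplitude estimation. For a nearly uniform distribution, this multiplies an evaluation cost of $\sqrt n$ by $1/\varepsilon$ repetitions.

We instead build a quantum *memory* that holds partial information about all symbols. Given the memory, the entropy can be written into the phase of a *pointer* register at a much lower cost. Such a split into setup and cheap later steps is familiar from quantum walks [16]. The saving arises because one query acts on all symbols simultaneously, so that their individual costs add in squares.

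In Section 3, we recall how an identity between inner products yields a query algorithm. This is the adversary method for general oracles [17, 18], in the form developed in [19, 20]. We then prove the lemma that lets all modes of a coherent state share one query.

In Section 4, we state a general theorem for functions that are mixtures of $x\mapsto ax/(a+x)$, and construct the estimator. The memory is a coherent state whose amplitudes are resolvents of $\rho_v$. The key observation is that one bilinear expression determines both the overlap of two memories and the difference of the two entropies.

In Section 5, we bound the cost of the memory and the pointer. In Section 6, we deduce the upper bounds of Theorems 1 and 2.

In Section 7, we prove the lower bound. We combine moment matching [2] with a one-symbol hybrid argument and the polynomial method, following Kayal, Magniez, Sen, and Szabó [21], who used this combination for image-size and junta testing. Our priors are modeled on Špalek's dual polynomial for OR [22].

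Appendix A proves Theorems 3 and 4.

## 3 From inner products to algorithms

Inner products are linear in the second argument, and all Hilbert spaces are separable. Let $V$ be the set of vectors $v$ allowed by the problem. A *kernel* is a function $L:V\times V\to\mathbb C$, and we write $L^*(v,w):=\overline{L(w,v)}$.

**Definition.** A kernel $L$ has *cost at most $C$* if there are a Hilbert space $\mathcal M$ and vectors $A_v\in\mathcal H\otimes\mathcal M$ and $B_v\in\mathcal M$ such that, for all $v,w\in V$,
$$L(v,w)=\langle A_v,(v-w)\otimes B_w\rangle,\qquad \|A_v\|^2\le C,\qquad\|B_v\|^2\le C.$$

By rescaling, it suffices that $\sup\|A_v\|\cdot\sup\|B_v\|\le C$. Multiplying $L$ by $\xi(v)\zeta(w)$ with $|\xi|,|\zeta|\le1$ does not increase its cost.

Taking direct sums of the vectors shows that cost is subadditive. Likewise, if $L_s$ has cost at most $C(s)$, then $\int L_s\,ds$ has cost at most $\int C(s)\,ds$, provided the vectors depend measurably on $s$. In our applications they are piecewise continuous in $s$.

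The next lemma is a form of the known conversion from adversary solutions to algorithms [17, 19, 20]. We include its proof because our set of oracles is infinite.

**Lemma 1.** *Let $\tau_v$, $v\in V$, be unit vectors satisfying*
$$1-\langle\tau_v,\tau_w\rangle=L(v,w)+L^*(v,w),$$
*where $L$ has cost at most $C$. Then for every $\eta>0$, an algorithm with $O(1+C/\eta^2)$ queries prepares $\tau_v$, together with a fixed auxiliary state, to within distance $\eta$.*

*Proof.* Adjoin a unit vector $e\perp\mathcal H$, and let
$$O_v:=I-(e-v)(e-v)^\dagger .$$
This Hermitian unitary exchanges $e$ and $v$. It is implemented with two queries, by conjugating the exchange of $e$ and $|0\rangle$ with $U$. We let it act on the first factor of $(\mathbb Ce\oplus\mathcal H)\otimes\mathcal M$, and on each summand of a direct sum of such spaces. Define
$$x_v:=O_vA_v,\qquad y_v:=e\otimes B_v,\qquad c_v:=\tfrac1{\sqrt2}\big((x_v+y_v)\oplus O_v(x_v-y_v)\big).$$
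Then $\|c_v\|^2\le2C$. The operator $R:=I-O_vO_w$ satisfies $O_vRO_w=-R$. Therefore,
$$
\begin{aligned}
\langle c_v,Rc_w\rangle&=\langle x_v,Ry_w\rangle+\langle y_v,Rx_w\rangle\\
&=\langle A_v,(O_v-O_w)y_w\rangle+\langle(O_w-O_v)y_v,A_w\rangle\\
&=L(v,w)+L^*(v,w).
\end{aligned}
$$
Fix a unit vector $\xi$ in the space containing the $\tau_v$. By the hypothesis, the families $\xi\oplus O_vc_v$ and $\tau_v\oplus c_v$ have the same inner products. After enlarging the first summand if necessary, there is thus one unitary $Q$, independent of $v$, with
$$Q(\xi\oplus O_vc_v)=\tau_v\oplus c_v .$$

Take $m$ copies of the first summand and one copy of the second. Start with $\xi/\sqrt m$ in each of the $m$ copies and $0$ in the last summand. For $j=1,\dots,m$, apply $O_v$ to the last summand, and then apply $Q$ to the $j$-th copy together with the last summand.

Had the last summand started at $c_v/\sqrt m$, it would return to this value after each step, and every copy would end at $\tau_v/\sqrt m$. Hence the actual output is within $2\|c_v\|/\sqrt m$ of $m^{-1/2}\sum_j|j\rangle\otimes\tau_v$. It suffices to take $m=\lceil8C/\eta^2\rceil$.

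Finally, each intermediate state is a polynomial in the entries of $O_v$ with finitely many vector coefficients. These coefficients span a finite-dimensional space, so the algorithm can be run on a finite register. ∎

For a vector $\varphi$ in a Hilbert space $\mathfrak h$, the *coherent state* with amplitude $\varphi$ is the unit vector
$$\Phi(\varphi):=e^{-\|\varphi\|^2/2}\bigoplus_{j\ge0}\frac{\varphi^{\otimes j}}{\sqrt{j!}}$$
in the symmetric Fock space over $\mathfrak h$. Given a family $\varphi_v$, write $\Phi_v:=\Phi(\varphi_v)$ and
$$K(v,w):=\langle\Phi_v,\Phi_w\rangle=\exp\big(\langle\varphi_v,\varphi_w\rangle-\tfrac12\|\varphi_v\|^2-\tfrac12\|\varphi_w\|^2\big).\tag{4}$$

**Lemma 2.** *For any $\gamma_v\in\mathcal H$ and $G_v\in\mathcal H\otimes\mathfrak h$, the kernel*
$$K(v,w)\Big(\langle\gamma_v,v-w\rangle+\big\langle G_v,(v-w)\otimes(\varphi_w-\varphi_v)\big\rangle\Big)$$
*has cost at most $\sup_v(\|\gamma_v\|^2+\|G_v\|^2)^{1/2}$.*

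*Proof.* The annihilation operators $\mathsf a(h)$, $h\in\mathfrak h$, satisfy $\mathsf a(h)\Phi_w=\langle h,\varphi_w\rangle\Phi_w$ and $[\mathsf a(h),\mathsf a(h)^\dagger]=\|h\|^2$. Define the linear map
$$D_vh:=\big(\mathsf a(h)^\dagger-\langle\varphi_v,h\rangle\big)\Phi_v .$$
The first relation gives
$$\langle D_vh,\Phi_w\rangle=\langle h,\varphi_w-\varphi_v\rangle K(v,w).$$
In particular, the range of $D_v$ is orthogonal to $\Phi_v$. Since $\mathsf a(h)-\langle h,\varphi_v\rangle$ annihilates $\Phi_v$, the second relation gives $\|D_vh\|=\|h\|$.

Now take $A_v:=\gamma_v\otimes\Phi_v+(I\otimes D_v)G_v$ and $B_w:=\Phi_w$. These vectors represent the stated kernel, with $\|A_v\|^2=\|\gamma_v\|^2+\|G_v\|^2$ and $\|B_w\|=1$. ∎

The vector $B_w$ has norm one however many modes are involved. This is the sense in which the modes share a query.

## 4 A resolvent estimator

Let $\mathcal A$ be the algebra of diagonal $n\times n$ matrices in the distribution setting, and of all $n\times n$ matrices in the state setting. Set $b=1$ and $b=n$, respectively. We equip $\mathcal A$ with the Hilbert–Schmidt inner product. In both settings $\rho_v\in\mathcal A$, and
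$$\operatorname{tr}(X\rho_v)=\langle v,Xv\rangle\quad\text{for all }X\in\mathcal A,\qquad\qquad \sum_{E_{kl}\in\mathcal A}E_{kl}E_{lk}=bI,\tag{5}$$
where the $E_{kl}$ are the matrix units.

Fix an interval $J=[a_0,a_1]\subset(0,\infty)$ and continuous weights $0<\lambda\le\nu$ on $J$. Write $z_a(x):=a/(a+x)$. For $x\in[0,1]$ and any continuous weight $\kappa$ on $J$, define
$$f(x):=\int_Jx\,z_a(x)\,\nu(a)\,da,\qquad g_\kappa(x):=\int_Jz_a(x)^2\kappa(a)\,da,$$
$$u(x):=\int_Jx\,z_a(x)^2\,\frac{\nu(a)^2}{a\lambda(a)}\,da.$$
Note that $g_\nu=f'$.

**Theorem 5 (Resolvent mixtures).** *Suppose there are numbers $W,Y>0$ and a real $c$ such that, for every $v\in V$ and $\rho=\rho_v$,*
$$\operatorname{tr}u(\rho)\le W,\qquad\operatorname{tr}\rho\,g_\lambda(\rho)^2\le Y^2,\qquad\operatorname{tr}\rho\,(g_\nu(\rho)-c)^2\le Y^2 .$$
*Then for every $\delta>0$, the value $F(v):=\operatorname{tr}f(\rho_v)$ can be estimated to within $\delta$, with probability at least $3/4$, using*
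$$O\Big(1+\sqrt{\frac{bW}\delta}+\frac Y\delta\Big)$$
*queries.*

We construct the estimator in this section and count its queries in the next.

### 4.1 The memory

Let $\mu:=\lambda/\delta$, and abbreviate $Z_v:=z_a(\rho_v)\in\mathcal A$, leaving $a$ implicit. The *memory* is the coherent state $\Phi_v$ with amplitude
$$\varphi_v(a):=\sqrt{\mu(a)}\,\big(\sqrt a\,Z_v,\ Z_vv\big),\qquad\varphi_v\in\mathfrak h:=L^2(J;\mathcal A\oplus\mathcal H).$$
Define the kernels
$$\ell_a(v,w):=\langle Z_vv,\,Z_w(v-w)\rangle,\qquad \ell_\kappa:=\int_J\ell_a\,\kappa(a)\,da .$$

**Lemma 3.** *For all $v,w\in V$,*
$$K(v,w)=\exp\big(-\tfrac12(\ell_\mu+\ell_\mu^*)(v,w)\big),\qquad F(v)-F(w)=(\ell_\nu-\ell_\nu^*)(v,w).$$

*Proof.* Fix $a$ and let $X:=Z_vZ_w$. Then $\ell_a(v,w)=\langle v,X(v-w)\rangle$ and $\ell_a^*(v,w)=\langle w-v,Xw\rangle$. Hence
$$\ell_a+\ell_a^*=\langle v,Xv\rangle+\langle w,Xw\rangle-2\langle v,Xw\rangle,\qquad\ell_a-\ell_a^*=\langle v,Xv\rangle-\langle w,Xw\rangle .$$
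We have $(a+\rho_v)X=aZ_w$ and $X(a+\rho_w)=aZ_v$. Taking traces and using (5),
$$a\operatorname{tr}Z_w=a\operatorname{tr}X+\langle v,Xv\rangle,\qquad a\operatorname{tr}Z_v=a\operatorname{tr}X+\langle w,Xw\rangle.\tag{6}$$

Let $\psi_v:=(\sqrt aZ_v,Z_vv)$. Then $\langle\psi_v,\psi_w\rangle=a\operatorname{tr}X+\langle v,Xw\rangle$. Setting $w=v$ and using (6) gives $\|\psi_v\|^2=a\operatorname{tr}Z_v$. By (6) again,
$$\|\psi_v\|^2+\|\psi_w\|^2-2\langle\psi_v,\psi_w\rangle=\ell_a+\ell_a^*.$$
Integrating against $\mu$ and applying (4) proves the first claim.

For the second claim, $xz_a(x)=a(1-z_a(x))$ implies
$$F(v)-F(w)=\int_Ja(\operatorname{tr}Z_w-\operatorname{tr}Z_v)\,\nu(a)\,da .$$
By (6), the factor multiplying $\nu(a)$ equals $\ell_a-\ell_a^*$. ∎

### 4.2 The pointer

Since $f$ is nonnegative and increasing, $0\le F(v)\le nf(1)$. Choose an integer $M\ge nf(1)/\delta+2$. The *pointer* is
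$$\chi_v:=\frac1{\sqrt M}\sum_{j=0}^{M-1}e^{is_jF(v)}|j\rangle,\qquad s_j:=\frac{2\pi j}{M\delta}.$$
By the standard analysis of phase estimation [23], measuring $\chi_v$ in the Fourier basis returns $\lfloor F(v)/\delta\rfloor$ or $\lceil F(v)/\delta\rceil$ with probability at least $8/\pi^2$.

The estimator uses Lemma 1 to prepare $\tau_v:=\Phi_v\otimes\chi_v$ to within distance $1/20$. It then measures the pointer and multiplies the outcome by $\delta$. Its success probability is at least $8/\pi^2-1/20>3/4$.

## 5 Bounding the cost

To apply Lemma 1, we split
$$1-\langle\tau_v,\tau_w\rangle=\big(1-K(v,w)\big)+K(v,w)\big(1-\langle\chi_v,\chi_w\rangle\big)\tag{7}$$
and treat the two terms separately. For $t\in[0,1]$, let
$$K_t:=\exp\big(-\tfrac t2(\ell_\mu+\ell_\mu^*)\big).$$
By Lemma 3, this is the kernel (4) of the amplitudes $\sqrt t\,\varphi_v$. In particular, $K_0=1$, $K_1=K$, and $K_t^*=K_t$.

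**Lemma 4.** *For $t\in(0,1]$, a continuous real weight $\kappa$, and a real $c$, the kernel*
$$K_t(v,w)\big(\ell_\kappa(v,w)-c\langle v,v-w\rangle\big)$$
*has cost at most*
$$\sup_v\left(\operatorname{tr}\rho_v\big(g_\kappa(\rho_v)-c\big)^2+\frac bt\int_J\operatorname{tr}(\rho_vZ_v^2)\,\frac{\kappa(a)^2}{a\mu(a)}\,da\right)^{1/2}.$$

*Proof.* Write
$$\ell_a(v,w)=\langle Z_v^2v,v-w\rangle+\langle Z_vv,(Z_w-Z_v)(v-w)\rangle .$$
We apply Lemma 2 to the amplitudes $\sqrt t\,\varphi_v$, with
$$\gamma_v:=\big(g_\kappa(\rho_v)-c\big)v,\qquad G_v(a):=\frac{\kappa(a)}{\sqrt{ta\mu(a)}}\sum_{E_{kl}\in\mathcal A}(E_{lk}Z_vv)\otimes(E_{kl},0).$$
The vector $\gamma_v$ accounts for the first part of $\ell_\kappa$ and for the term with $c$. The vector $G_v$ accounts for the second part, because
$$
\begin{aligned}
\big\langle G_v,(v-w)\otimes\sqrt t(\varphi_w-\varphi_v)\big\rangle
&=\int_J\sum_{E_{kl}\in\mathcal A}\langle Z_vv,E_{kl}(v-w)\rangle\,(Z_w-Z_v)_{kl}\,\kappa(a)\,da\\
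&=\int_J\langle Z_vv,(Z_w-Z_v)(v-w)\rangle\,\kappa(a)\,da .
\end{aligned}
$$
By (5), $\|\gamma_v\|^2=\operatorname{tr}\rho_v(g_\kappa(\rho_v)-c)^2$ and
$$\sum_{E_{kl}\in\mathcal A}\|E_{lk}Z_vv\|^2=b\operatorname{tr}(\rho_vZ_v^2).$$
These give the stated bound. ∎

### 5.1 Cost of the memory

Differentiating $K_t$ in $t$ yields
$$1-K=L_1+L_1^*,\qquad L_1:=\frac12\int_0^1K_t\,\ell_\mu\,dt .$$
Apply Lemma 4 with $\kappa=\mu$ and with $0$ in place of $c$. We have $g_\mu=g_\lambda/\delta$. Since $\lambda\le\nu$, we also have $\mu/a\le\nu^2/(\delta a\lambda)$. The cost of $L_1$ is therefore at most
$$\frac12\int_0^1\Big(\frac{Y^2}{\delta^2}+\frac{bW}{t\delta}\Big)^{1/2}dt\le\frac Y{2\delta}+\sqrt{\frac{bW}\delta}.\tag{8}$$

### 5.2 Cost of the pointer

Let $\Delta(v,w):=F(v)-F(w)$, and let $\theta(s)\in[0,1]$ be the fraction of indices $j$ with $s_j>s$. Then
$$1-\langle\chi_v,\chi_w\rangle=\frac1M\sum_j\big(1-e^{-is_j\Delta}\big)=i\Delta\int_0^{2\pi/\delta}\theta(s)e^{-is\Delta}\,ds .$$
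The kernel $\langle v,v-w\rangle=1-\langle v,w\rangle$ is unchanged by the operation $*$. Hence Lemma 3 gives
$$\Delta=\tilde\ell-\tilde\ell^*,\qquad\tilde\ell(v,w):=\ell_\nu(v,w)-c\langle v,v-w\rangle .$$
The kernels $K$ and $e^{-is\Delta}$ are also unchanged by $*$. The second term of (7) thus equals $L_2+L_2^*$, where
$$L_2:=i\int_0^{2\pi/\delta}\theta(s)\,e^{-is\Delta}\,K\,\tilde\ell\;ds .$$
The factor $e^{-is\Delta}=e^{-isF(v)}e^{isF(w)}$ does not increase the cost. By Lemma 4 with $t=1$ and $\kappa=\nu$, the cost of $L_2$ is at most
$$\frac{2\pi}\delta\big(Y^2+b\delta W\big)^{1/2}\le\frac{2\pi Y}\delta+2\pi\sqrt{\frac{bW}\delta}.\tag{9}$$

Lemma 1 with $L=L_1+L_2$, together with (7)–(9), proves Theorem 5. ∎

## 6 Shannon and von Neumann entropy

Suppose that $\rho=\rho_v$ has at most $r$ nonzero eigenvalues $x_1,x_2,\dots$. We apply Theorem 5 with $\delta=\varepsilon/2$ and
$$a_0:=\frac\varepsilon{4r},\qquad a_1:=\frac4\varepsilon,\qquad\nu(a):=\frac1a,\qquad\lambda(a):=\frac{\min\{1,a^{-1/2}\}}a,\qquad c:=\log a_1 .$$
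For these weights,
$$f(x)=x\log\frac{a_1+x}{a_0+x}.$$

### 6.1 Bounding the bias

Since $\sum_ix_i=1$,
$$\operatorname{tr}f(\rho)-c-S(\rho)=\sum_ix_i\log\Big(1+\frac{x_i}{a_1}\Big)-\sum_ix_i\log\Big(1+\frac{a_0}{x_i}\Big).$$
The first sum lies in $[0,1/a_1]$ and the second in $[0,ra_0]$. Hence $F(v)-c$ is within $\varepsilon/4$ of the entropy. Subtracting $c$ from the estimate of $F(v)$ therefore gives error at most $\varepsilon$.

### 6.2 Bounding the number of queries

We have $u(0)=0$, and for $x\in(0,1]$,
$$u(x)=\int_J\frac{x\max\{1,\sqrt a\}}{(a+x)^2}\,da\le\int_0^\infty\frac{x\,da}{(a+x)^2}+\int_1^\infty a^{-3/2}\,da=3 .$$
We can thus take $W=3r$. Next,
$$0\le g_\lambda(x)\le\int_0^1\frac{da}{a+x}+\int_1^\infty a^{-3/2}\,da\le\log\frac1x+3 .$$
Since $g_\nu=f'$,
$$|g_\nu(x)-c|=\Big|\log\Big(1+\frac x{a_1}\Big)-\log(a_0+x)+\frac x{a_1+x}-\frac x{a_0+x}\Big|\le\log\frac1x+3 .$$

It remains to bound $\sum_ix_i\log^2(1/x_i)$. The eigenvalues $x_i\ge r^{-2}$ contribute at most $4\log^2r$. Each smaller eigenvalue contributes at most $3\sqrt{x_i}\le3/r$. We can therefore take $Y=O(\log2r)$, and Theorem 5 uses
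$$O\Big(\sqrt{\frac{br}\varepsilon}+\frac{\log2r}\varepsilon\Big)$$
queries. With $b=1$ this is the upper bound of Theorem 1, and with $b=n$ it is Theorem 2. ∎

## 7 Lower bounds

We prove the lower bounds for the oracle that returns the entries of a string $x\in[n]^N$, where the target distribution is the empirical distribution of $x$. One such query prepares $N^{-1/2}\sum_j|x_j\rangle|j\rangle$, so the bounds carry over to the model of Section 1.

Suppose that a $T$-query algorithm estimates a continuous function $\Psi(p)$ with error $\varepsilon$. By taking a median of constantly many runs, we may assume that it fails with probability at most $0.01$.

Draw the entries of $x$ independently from $p$. For any finite set of distributions $p$ and all large enough $N$, the output is then within $2\varepsilon$ of $\Psi(p)$ with probability at least $0.98$. By the polynomial method [24], the probability that the output exceeds a fixed threshold is a polynomial $P(p)$ of degree at most $2T$. This polynomial takes values in $[0,1]$ on the simplex.

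### 7.1 Two-point bounds

Let
$$p(y):=\Big(1-y,\frac y{n-1},\dots,\frac y{n-1}\Big).$$

**Lemma 5.** *If $y,y'\in[0,1/3]$ and $|\Psi(p(y))-\Psi(p(y'))|>4\varepsilon$, then $T=\Omega\big(1/|\sqrt y-\sqrt{y'}|\big)$.*

*Proof.* Place the threshold midway between the two values of $\Psi$. Then $P(p(y))$ and $P(p(y'))$ differ by at least $0.96$. The function $P(p(\sin^2\vartheta))$ is a trigonometric polynomial of degree at most $4T$ that is bounded by one. By Bernstein's inequality, its derivative is at most $4T$ in absolute value. Finally, $\arcsin$ is $2$-Lipschitz on $[0,1/\sqrt3]$. ∎

For $y\le1/3$,
$$\frac d{dy}H(p(y))=\log\frac{(1-y)(n-1)}y\ge\log n .$$
Taking $y=1/4$ and $y'=y+5\varepsilon/\log n$ shows that estimating $H$ requires
$$T=\Omega\Big(\frac{\log n}\varepsilon\Big).\tag{10}$$

### 7.2 Moment-matching priors

Let $f_1(x):=-x\log x$, and $f_\alpha(x):=x^\alpha$ for $\alpha\in(0,1)$. Write $F_\alpha(p)=\sum_if_\alpha(p_i)$, so that $F_1=H$.

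**Lemma 6.** *There is an absolute constant $C_0$ with the following property. For every integer $k\ge2$, there are finitely supported random variables $S_+,S_-\in\{0\}\cup[1,k^2]$ with $\mathbb ES_+=\mathbb ES_-\le C_0$ such that, for every $0<h\le1/(2k^2)$:*

1. *For $\alpha\in(0,1]$,*
$$|\mathbb Ef_\alpha(hS_+)-\mathbb Ef_\alpha(hS_-)|\ge c_\alpha h^\alpha,$$
*where $c_\alpha>0$ depends only on $\alpha$.*
2. *If $q$ is a polynomial of degree at most $2T$ with $|q|\le1$ on $[0,1/2]$, then*
$$|\mathbb Eq(hS_+)-\mathbb Eq(hS_-)|\le(32T^2h)^{k+2}.$$

*Proof.* Let $\mathcal N:=\{2,3\}\cup\{1,4,9,\dots,k^2\}$ and $m:=|\mathcal N|=k+2$. Let $\Pi$ be the product of the elements of $\mathcal N$. For $s\in\mathcal N\cup\{0\}$, define
$$\omega_s:=\frac{(-1)^m\,\Pi}{\prod_{t\in\mathcal N\cup\{0\},\,t\ne s}(s-t)} .$$
Then $\omega_0=1$, and $\sum_s\omega_s\,q(s)$ is $(-1)^m\Pi$ times the $m$-th divided difference of $q$ at these nodes. In particular, this sum vanishes for polynomials of degree less than $m$.

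For $s\in\mathcal N$, we have $|\omega_s|=\prod_{t\in\mathcal N,\,t\ne s}t/|s-t|$. Thus, for $1\le j\le k$,
$$|\omega_{j^2}|=\frac{2\,(k!)^2}{(k-j)!\,(k+j)!}\cdot\frac6{|(j^2-2)(j^2-3)|}\le\frac{12}{|(j^2-2)(j^2-3)|}.$$
The weights $\omega_2$ and $\omega_3$ are bounded uniformly in $k$, since $\prod_{j\ge1}|1-s/j^2|$ converges to a nonzero limit for $s=2,3$. Hence $\sum_s|\omega_s|(1+s)\le C_0$ for an absolute constant $C_0$.

The positive and negative parts of $\omega$ have the same total mass, which lies in $[1,C_0]$. Normalize them to obtain the laws of $S_+$ and $S_-$. Their means are equal and at most $C_0$.

For the first claim, the divided difference of $s\mapsto1/(a+s)$ gives
$$\sum_s\omega_s\frac s{a+s}=-\prod_{t\in\mathcal N}\Big(1+\frac at\Big)^{-1}\le-e^{-3a},$$
where we used $\sum_{t\in\mathcal N}1/t\le3$. We also have the standard representations
$$s^\alpha=\frac{\sin\pi\alpha}\pi\int_0^\infty\frac s{a+s}\,a^{\alpha-1}\,da,\qquad-s\log s=\int_0^\infty\Big(\frac s{a+s}-\frac s{a+1}\Big)da .\tag{11}$$
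Linear functions of $s$ are annihilated by $\omega$. Therefore $|\sum_s\omega_sf_\alpha(s)|$ is at least a positive constant depending only on $\alpha$. The claim follows because $f_\alpha(hs)-h^\alpha f_\alpha(s)$ is linear in $s$.

For the second claim, V. A. Markov's inequality [25] states that a polynomial of degree $D$ bounded by one on $[-1,1]$ has $m$-th derivative at most $D^{2m}/(2m-1)!!$ in absolute value there. After rescaling, $|q^{(m)}|\le(16T^2)^m/(2m-1)!!$ on $[0,1/2]$. The mean value theorem for divided differences yields
$$\Big|\sum_s\omega_sq(hs)\Big|\le\frac{\Pi\,(16T^2h)^m}{m!\,(2m-1)!!}=\frac{\Pi}{(2m)!}(32T^2h)^m .$$
Finally, $\Pi=6(k!)^2\le(2m)!$. ∎

### 7.3 The hybrid argument

**Lemma 7.** *Fix $\alpha\in(0,1]$. Let $n$ be sufficiently large and $\varepsilon$ sufficiently small, and assume $\varepsilon\ge1/n$ if $\alpha=1$. Then estimating $F_\alpha$ with error $\varepsilon$ requires $\Omega\big((n/\varepsilon)^{1/(2\alpha)}\big)$ queries. For $\alpha<1$, the same holds for $\log F_\alpha$.*

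*Proof.* Let $\beta\ge1$ be a large constant depending on $\alpha$, and take $\varepsilon$ small enough that $C_0\beta\varepsilon\le1/4$. Set
$$k:=\lceil2\log_2n\rceil,\qquad h:=(\beta\varepsilon/n)^{1/\alpha}\le\beta\varepsilon/n .$$
Under the prior $\pm$, draw $X_1,\dots,X_{n-1}$ independently, each distributed as $hS_\pm$. Let $\Sigma:=\sum_iX_i$ and
$$p:=(X_1,\dots,X_{n-1},1-\Sigma).$$
Below, $o(\cdot)$ refers to $n\to\infty$ and is uniform in $\varepsilon$.

Whichever of the two laws each $X_i$ follows, we have $X_i\le k^2/n$ and $\mathbb E\Sigma\le1/4$. Hoeffding's inequality then gives
$$\Pr(\Sigma>1/2)\le e^{-n/(8k^4)}.\tag{12}$$

*The values are separated.* For $\alpha<1$, we have $f_\alpha(X_i)\le\beta\varepsilon k^{2\alpha}/n$. For $\alpha=1$, we have $h\ge n^{-2}$, and so $f_1(X_i)\le2\beta\varepsilon k^2(\log n)/n$. In both cases, $\sum_{i<n}f_\alpha(X_i)$ has standard deviation $o(\varepsilon)$.

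The sum $\Sigma$ also has standard deviation $o(\varepsilon)$, and its mean is the same under both priors. Since $f_\alpha$ is Lipschitz on $[1/2,1]$, with probability $1-o(1)$ the value $F_\alpha(p)$ is within $o(\varepsilon)$ of
$$F_\pm:=(n-1)\,\mathbb Ef_\alpha(hS_\pm)+f_\alpha(1-\mathbb E\Sigma).$$
By Lemma 6, $|F_+-F_-|\ge c_\alpha\beta\varepsilon/2$. For $\alpha<1$, both values lie in $[3/4,5/4]$, so their logarithms differ by at least $c_\alpha\beta\varepsilon/3$.

Choose $\beta$ so that these gaps exceed $5\varepsilon$, and place the threshold in the middle. Define $P(p):=0$ when $\Sigma>1$. For large $n$, the expectations of $P(p)$ under the two priors then differ by at least $0.9$.

*Few queries cannot separate the priors.* Suppose that $T^2\le1/(64h)$. Change the law of the $X_i$ from $+$ to $-$, one coordinate at a time.

Condition on the other coordinates. If their sum is at most $1/2$, then $P(p)$ is a polynomial of degree at most $2T$ in the remaining coordinate, and is bounded by one on $[0,1/2]$. By Lemma 6, its expectation changes by at most $2^{-k}\le n^{-2}$. The other case has probability bounded by (12).

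The total change is at most $n\big(n^{-2}+e^{-n/(8k^4)}\big)=o(1)$, a contradiction. Hence $T>1/(8\sqrt h)$. ∎

For $\alpha=1$, Lemma 7 gives $T=\Omega(\sqrt{n/\varepsilon})$ when $n$ is large and $\varepsilon\ge1/n$. In the remaining cases $\sqrt{n/\varepsilon}=O(1/\varepsilon)$, which is covered by (10). This completes the proof of Theorem 1. ∎

## Appendix A Tsallis and Rényi entropy

Fix $\alpha\in(0,1)$. Constants in this appendix may depend on $\alpha$.

### A.1 Estimating the power sum

**Lemma 8.** *Under the promise $F_\alpha(p)\le R$, one can estimate $F_\alpha(p)$ to within $\delta$, with probability at least $3/4$, using*
$$O\Big(1+\Big(\frac n\delta\Big)^{1/(2\alpha)}+\mathbb 1_{\alpha>1/2}\cdot\frac{n^{(1-\alpha)/(2\alpha)}R^{1-1/(2\alpha)}}\delta\Big)$$
*queries.*

*Proof.* Let $\sigma:=(\sin\pi\alpha)/\pi$. Apply Theorem 5 with accuracy $\delta/2$, with $c=0$, and with $\lambda(a)=\nu(a)=\sigma a^{\alpha-2}$. By (11),
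$$0\le x^\alpha-f(x)\le\frac{\sigma a_0^\alpha}\alpha+\frac{\sigma x\,a_1^{\alpha-1}}{1-\alpha}.$$
Choosing $a_0=\Theta((\delta/n)^{1/\alpha})$ with a small constant, and $a_1$ sufficiently large, makes the total bias at most $\delta/2$. Next,
$$u(x)=\sigma\int_J\frac{x\,a^{\alpha-1}}{(a+x)^2}\,da\le\sigma a_0^{\alpha-1}.$$
Thus $W=O(na_0^{\alpha-1})$ and $\sqrt{W/\delta}=O(a_0^{-1/2})$, which is the second term of the claimed bound. Furthermore,
$$g_\nu(x)=\sigma\int_J\frac{a^\alpha}{(a+x)^2}\,da=O\big(\max\{x,a_0\}^{\alpha-1}\big).$$

If $\alpha\le1/2$, then $xg_\nu(x)^2=O(a_0^{2\alpha-1})$. Hence $Y/\delta=O((na_0)^{-1/2})$, which is absorbed in the second term.

If $\alpha>1/2$, then $xg_\nu(x)^2=O(x^{2\alpha-1})$. By concavity of $y\mapsto y^{2-1/\alpha}$,
$$\sum_ip_i^{2\alpha-1}\le n^{1/\alpha-1}R^{2-1/\alpha}.$$
This gives the third term. ∎

### A.2 Upper bounds

The promise $F_\alpha\le n^{1-\alpha}$ always holds. Lemma 8 with $R=n^{1-\alpha}$ and $\delta=(1-\alpha)\varepsilon$ proves the upper bound of Theorem 3.

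For Rényi entropy, we first locate $F_\alpha\in[1,n]$ up to a constant factor. Start with $j=\lceil\log_2n\rceil$ and $R=2^j$. At level $j$, estimate $F_\alpha$ to within $R/8$ under the promise $F_\alpha\le R$. Take a median of $O(j+1)$ runs, so that the failure probability is at most $2^{-j}/100$. If $j\ge1$ and the estimate is at most $3R/8$, decrease $j$ by one and repeat. Otherwise stop.

With probability at least $0.98$, the promise holds at every level visited, and the final $R$ satisfies $R/4\le F_\alpha\le R$. By Lemma 8, the number of queries is
$$O\Big(\sum_{j=0}^{\lceil\log_2 n\rceil}(j+1)(n/2^j)^{1/(2\alpha)}\Big)=O\big(n^{1/(2\alpha)}\big).$$

Now apply Lemma 8 once more, with $\delta=(1-\alpha)\varepsilon R/8$. The relative error in $F_\alpha$ is at most $(1-\alpha)\varepsilon/2$, so the error in the Rényi entropy is at most $\varepsilon$. The overall success probability exceeds $2/3$. Since $R\ge1$, the number of queries is within the bound of Theorem 4.

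### A.3 Lower bounds

For large $n$, Lemma 7 gives the term $(n/\varepsilon)^{1/(2\alpha)}$ in both theorems. The remaining cases follow from Lemma 5. We have
$$F_\alpha(p(y))=(1-y)^\alpha+(n-1)^{1-\alpha}y^\alpha .$$
On $(0,1/3]$, its derivative is $\Omega(n^{1-\alpha}y^{\alpha-1})$. Let $C$ be a large constant and $\varepsilon$ sufficiently small.

- **Bounded $n$.** Take $y=0$ and $y'=(C\varepsilon)^{1/\alpha}$. Both $F_\alpha$ and $\log F_\alpha$ change by $\Omega(C\varepsilon)$, so $T=\Omega(\varepsilon^{-1/(2\alpha)})$.
- **Tsallis entropy.** Take $y=1/4$ and $y'=y+C\varepsilon n^{\alpha-1}$. Then $F_\alpha$ changes by $\Omega(C\varepsilon)$, so $T=\Omega(n^{1-\alpha}/\varepsilon)$.
- **Rényi entropy.** Take $y=n^{1-1/\alpha}/4$ and $y'=(1+C\varepsilon)y$. Then $F_\alpha$ stays in $[1,2]$ and changes by $\Omega(C\varepsilon)$, so $T=\Omega(1/(\varepsilon\sqrt y))=\Omega(n^{(1-\alpha)/(2\alpha)}/\varepsilon)$.

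This completes the proofs of Theorems 3 and 4. ∎
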